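\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{}{,}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\Pa}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Quadratic Functional Estimation and Testing for Multivariate Isotonic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a signal is known only to increase in each of $d\ge2$ variables, it can be estimated at a rate that is well understood. The corresponding rates for estimating its squared norm, or for comparing it with a second signal, have remained open. In this paper, we determine them up to constant factors in the white noise, Poisson and density models. The minimax error for $\int f^2$ is $n^{-1/2}+n^{-(2d+1)/\{d(d+2)\}}$. For testing equality of two signals from samples of sizes $n\le m$, the squared separation radius is the larger of $n^{-2/(d+1)}$ and $(n^2m^{1/d})^{-1/(d+2)}$. Two-sample testing is therefore harder than goodness-of-fit testing by a power of $n$, although the class is convex and the noise may be homoscedastic. We also find the whole sample size region for likelihood-free testing. All rates are attained by one two-step procedure, which learns a partition from part of the data and evaluates a cross-product statistic on it. The matching lower bounds hide a thin random layer inside a slab that the data cannot resolve.
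\end{abstract}

\section{Introduction}
\label{sec:intro}

Monotonicity is among the most common assumptions in nonparametric statistics, because subject knowledge often gives the direction of an effect without saying anything about its smoothness. Let $\Omega=[0,1)^d$ with $d\ge2$, and let $\F$ be the class of functions $f:\Omega\to[0,1]$ that are nondecreasing in each coordinate. Estimation of $f$ itself has been studied extensively \citep{cgs2018,han2019,deng2020}. With $n$ observations, the minimax squared error is of order $n^{-1/d}$, up to logarithmic factors.

Many questions concern a single number or a single decision. The basic examples are estimating $Q(f)=\int f^2$, testing whether $f$ equals a given function (goodness of fit), and testing whether two unknown functions are equal (the two-sample problem). For smoothness classes these problems have a common solution. With smoothness $\sigma$, the squared testing radius is $n^{-4\sigma/(4\sigma+d)}$ for one sample or two \citep{ingster2003,arias2018}. The error for $Q(f)$ is the same quantity plus $n^{-1/2}$ \citep{bickel1988,donoho1990,laurent2000}. Sharp results are also available for other orthosymmetric classes \citep{baraud2002,cai2005,jia2025} and for testing at the apex of a cone \citep{wei2019}. For monotone densities of one variable, plug-in estimators of smooth functionals are efficient \citep{mukherjee2019}.

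However, these results do not determine the rates for $\F$. A regular grid of side $r$ approximates a member of $\F$ with squared error $O(r)$. The existing theory thus applies with $\sigma=1/2$ and gives the upper bound $n^{-2/(d+2)}$. In the other direction, random signs on the antichain of \citet{han2019} give the lower bound $n^{-2/(d+1)}$. We know of no better bounds in the literature. In particular, they leave undecided whether $Q(f)$ can be estimated at the rate $n^{-1/2}$ when $d=3$.

In this paper we close the gap for all three problems and every $d\ge2$, with no logarithmic loss. The answers are not the same. The squared goodness-of-fit radius is $n^{-2/(d+1)}$, whereas the squared two-sample radius is
\begin{equation}\label{eq:new}
n^{-\frac{2d+1}{d(d+2)}} .
\end{equation}
The error for $Q(f)$ is \eqref{eq:new} plus $n^{-1/2}$. It is $n^{-7/15}$ when $d=3$, so root-$n$ estimation is impossible there.

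The difference comes from not knowing where the signal is steep. Fine structure in a monotone function can carry substantial energy only near a jump. The data locate a jump within a slab of width about $n^{-1/d}$, and no more precisely. A procedure may ignore fine structure outside the slab, but it has to search all of the slab unless a known null function says where the jump is.

Our results also bear on the relations between testing problems. For a centrally symmetric convex class of Gaussian means, subtracting the observations reduces two samples to one. The familiar separation between the two problems is for unrestricted discrete distributions \citep{paninski2008,chan2014,bhattacharya2015}, where it is caused by unknown and unequal cell variances. The class $\F$ gives a separation under white noise. \citet{gerber2024} found a common sample size region for likelihood-free testing in several classes, and \citet{jia2025} found different regions for $\ell_p$ bodies with $p<2$. We determine the region for $\F$. It has the two end points predicted by the formula of \citet{gerber2024}, but requires polynomially more data between them.

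Our procedure has two steps. The first grows a dyadic partition from a pilot observation, and the second computes an unbiased quadratic statistic on it. Several ingredients have precedents. Adaptive dyadic approximation goes back to \citet{birman1967}; it was used for monotone functions by \citet{gao2007} and for bounded variation in the plane by \citet{cohen1999}. Using part of a sample to choose the cells of a later test is the flattening idea of \citet{diakonikolas2016}. Comparing two mixtures cell by cell is a technique of \citet{robins2009}. What we add is a partition whose cells are much smaller than the resolution of the pilot, a bound on its cost, and a prior showing that this cost is unavoidable.

\section{Modeling the isotonic signals}
\label{sec:model}

Write $|V|$ for Lebesgue measure, $\|\cdot\|$ for the $L_2(\Omega)$ norm, and $\one=(1,\dots,1)$. Constants $c,C$ and those implied by $\lesssim$ and $\asymp$ depend only on $d$, unless stated otherwise.

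An {\em observation of $f$ with precision $n$} is a random set function $Y$ of one of two types. In the white noise model, $Y(V)=\int_Vf+n^{-1/2}W(V)$, where $W$ is standard Gaussian white noise. In the Poisson model, $nY$ is a Poisson process with intensity $nf$. We treat the models together through the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=.6in]
\item\label{p:split} By independent randomization, $Y$ can be converted to independent observations of $f$ with any precisions whose sum is at most $n$.
\item\label{p:var} The values of $Y$ on disjoint sets are independent, $EY(V)=\int_Vf$, and $\mathrm{var}\,Y(V)\le|V|/n$.
\item\label{p:exp} If $|\varphi|\le2\sqrt n$, then $E\exp\{\sqrt n(\int\varphi\,dY-\int\varphi f)\}\le\exp(2\|\varphi\|^2)$.
\item\label{p:lik} Let $f_0$ be bounded away from zero, and let $L_u$ be the likelihood ratio of $f_0+u$ to $f_0$. Then $E_{f_0}L_uL_{u'}=\exp(n\int uu'/\omega)$, where $\omega=1$ for white noise and $\omega=f_0$ in the Poisson model.
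\end{enumerate}
Property~\ref{p:split} holds by adding and subtracting independent noise, or by thinning. The others follow from the Gaussian and Poisson moment generating functions, and from $e^y-1-y\le2y^2$ for $|y|\le2$.

We consider two testing problems, with independent observations in each. In the {\em two-sample problem}, $Y^f$ has precision $n$, $Y^g$ has precision $m\ge n$, and we test $f=g$ against $\|f-g\|\ge\rho$. The value $m=\infty$ means that $g$ is known, which is the goodness-of-fit problem. In the {\em likelihood-free problem}, $Y^f$ and $Y^g$ both have precision $n$, and $\|f-g\|\ge\rho$. A third observation $Z$ has precision $m$, and we test whether it is an observation of $f$ or of $g$. Let $\rho_{\rm TS}(n,m)$ and $\rho_{\rm LF}(n,m)$ be the infima of those $\rho$ for which the two error probabilities of some test, each maximized over $f,g\in\F$, sum to at most $1/3$.

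Monotonicity enters through increments along the diagonal. Extend each $g\in\F$ by the value $1$ on $[0,\infty)^d\setminus\Omega$ and the value $0$ on $(-\infty,1)^d\setminus\Omega$. Put $h_j=2^{-j}$, and for $x\in\Omega$ and $t,r>0$ define
\[
\delta(x,t)=g(x+t\one)-g(x-t\one),\qquad
A(x,r)=\sup\{\delta(x,2h_j):\ j\ge0,\ h_j\,\delta(x,2h_j)\le r\}.
\]
The next theorem limits the total size of the steep regions over all scales at once. This is what removes logarithmic factors, including in the critical dimension $d=2$.

\begin{theorem}\label{thm:steep}
Let $g\in\F$. For any positive numbers $a_j$ with $a_{j+1}\ge2a_j$,
\begin{equation}\label{eq:pack}
\sum_{j\ge0}\frac{a_j}{h_j}\,\big|\{x\in\Omega:\delta(x,4h_j)\ge a_j\}\big|\le162\,d .
\end{equation}
Moreover, $\int_\Omega A(x,r)^2dx\le Cr$ for every $r>0$.
\end{theorem}

All proofs are given in the supplemental materials at the end of the paper.

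\section{Estimation and testing}
\label{sec:method}

In this section, we first describe the statistic for a given partition. We then construct the partition and combine the two.

\subsection{Bias and variance of a cross-product statistic}

Let $\Pa$ be a partition of $\Omega$ into $k$ cubes, and let $\Pi$ be the operator that averages over its cells. Suppose that $U_1,U_2$ are independent random set functions, each with independent values on disjoint sets. Suppose that both have mean $\int_Vu$, and that their variances are at most $6|V|/n$ and $18|V|/n'$, where $n'\le n$. Then
\begin{equation}\label{eq:T}
T=\sum_{q\in\Pa}\frac{U_1(q)U_2(q)}{|q|}
\quad\text{satisfies}\quad
ET=\|\Pi u\|^2,\qquad
\mathrm{var}\,T\le\frac{24\|\Pi u\|^2}{n'}+\frac{108\,k}{nn'} .
\end{equation}
If $U_2$ has mean $-\int_Vu$ instead, only the sign of $ET$ changes. We therefore want few cells and a small approximation error. A regular grid with squared error of order $r$ has $r^{-d}$ cells. We will reduce this number by a factor equal to the resolution of a pilot observation.

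\subsection{The first step: Learn a partition from a pilot observation}

Let $Y_0$ be an observation of $g$ with precision $2^{Jd}$, where $J\ge0$ is an integer. A dyadic cube of level $j$ is a half-open cube of the grid of side $h_j$ in $\Omega$. The average $\bar Y_0(q)=Y_0(q)/|q|$ over such a cube has standard deviation at most
\[
\lambda_j=2^{-(J-j)d/2}.
\]
We measure steepness around a cube $q$ of level $j$ by
\[
\widehat D(q)=\bar Y_0(q+3h_j\one)-\bar Y_0(q-3h_j\one).
\]
The first average is replaced by $1$, or the second by $0$, when its cube lies outside $\Omega$. Algorithm~\ref{alg:1} splits cubes for as long as their steepness is visible. If it stops at level $j$, the local increment is typically $O(\lambda_j)$, and cells of side $r/\lambda_j$ are fine enough.

\medskip
\begin{algorithm}[H]
\caption{Partition from a pilot $Y_0$ of precision $2^{Jd}$, with tolerance $r$.}\label{alg:1}
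Start from $\Omega$. Recursively split a cube $q$ of level $j<J$ into its $2^d$ children whenever $\widehat D(q)\ge(d+13)\lambda_j$. Call the resulting cubes leaves\;
Divide each leaf of level $j$ into equal dyadic cubes, with the largest side not exceeding $\min(h_j,r/\lambda_j)$. Call this partition $\Pa_0$\;
Let $\mathcal S_0$ be the set of dyadic cubes that strictly contain a cell of $\Pa_0$. Let $\mathcal S$ be the set of dyadic cubes whose closure meets the closure of a member of $\mathcal S_0$ of the same level\;
Return the partition $\Pa$ obtained from $\Omega$ by splitting exactly the cubes in $\mathcal S$\;
\end{algorithm}
\medskip

The last step is well defined because the parent of a member of $\mathcal S$ is again in $\mathcal S$. Let $s(x)$ be the side of the cell of $\Pa_0$ that contains $x$, and put
\[
B=\int_\Omega\delta\{x,2s(x)\}^2dx .
\]

\begin{theorem}\label{thm:partition}
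Let $g\in\F$ and $0<r\le h_J$. The partition $\Pa$ of Algorithm~\ref{alg:1}, with $k$ cells and averaging operator $\Pi$, satisfies
\[
Ek\le Ch_Jr^{-d},\qquad EB^2\le Cr^2 .
\]
For every realization of the pilot, $\|g-\Pi g\|^2\le B$ and
\begin{equation}\label{eq:relative}
\|f-g\|^2\le C\big\{\|\Pi(f-g)\|^2+B\big\}\qquad\text{for all }f\in\F .
\end{equation}
\end{theorem}

Inequality~\eqref{eq:relative} holds although the partition uses no information about $f$. If $f$ is steep where $g$ is not, monotonicity makes $f-g$ visible on a neighboring cell. For this reason the pilot can always be taken from the larger sample.

\subsection{The second step: Evaluate the statistic on the learned partition}

Split each observation into three independent parts of equal precision, indexed by $1,2,3$. When $g$ is known, first simulate an observation of it and set $m=3n^2$. The three problems use the following inputs.

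\begin{center}
\small
\begin{tabular}{lccccc}
\toprule
Problem & $n'$ & $p$ & Pilot & $U_1$ & $U_2$\\
\midrule
Estimation & $n$ & $n$ & $Y^f_1$ & $Y^f_2$ & $Y^f_3$\\
Two-sample & $n$ & $m$ & $Y^g_1$ & $Y^f_2-Y^g_2$ & $Y^f_3-Y^g_3$\\
Likelihood-free & $n\wedge m$ & $n\vee m$ & $Y^g_1$ if $n\ge m$, else $Z_1$ & $Y^f_2-Y^g_2$ & $2Z_3-Y^f_3-Y^g_3$\\
\bottomrule
\end{tabular}
\end{center}

\begin{algorithm}[H]
\caption{Two-step estimation and testing.}\label{alg:2}
Set $N=(nn')^{1/2}$. Take the largest $J$ with $2^{Jd}\le\min\{p/3,N^{2d/(d+1)}\}$, and set $r=(h_J/N^2)^{1/(d+2)}$\;
Reduce the precision of the pilot to $2^{Jd}$ and obtain $\Pa$ from Algorithm~\ref{alg:1}\;
Compute $T$ from \eqref{eq:T}\;
For estimation, return $T$. For two samples, reject if $T\ge C_1r$, where $C_1$ is a large constant. For the likelihood-free problem, attribute $Z$ to $f$ if $T>0$ and to $g$ otherwise\;
\end{algorithm}

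\section{Theoretical properties}
\label{sec:theory}

In this section, we show that Algorithm~\ref{alg:2} is rate optimal in each problem. All rates are values of one function,
\[
R(N,p)=\max\Big\{N^{-2/(d+1)},\ \big(N^2p^{1/d}\big)^{-1/(d+2)}\Big\}.
\]
The second term is a weighted geometric mean of the first term and $p^{-1/d}$. It is the larger of the two terms exactly when $p\le N^{2d/(d+1)}$. Throughout, $d\ge2$, and $n$ and $m$ exceed a constant depending on $d$. Theorems~\ref{thm:Q}--\ref{thm:LF} hold in both the white noise and the Poisson model.

\begin{theorem}\label{thm:Q}
From an observation with precision $n$,
\[
\inf_{\widehat Q}\sup_{f\in\F}\big[E\{\widehat Q-Q(f)\}^2\big]^{1/2}
\asymp n^{-1/2}+R(n,n)=n^{-1/2}+n^{-\frac{2d+1}{d(d+2)}} .
\]
\end{theorem}

\begin{theorem}\label{thm:TS}
Uniformly in $n\le m\le\infty$, we have $\rho_{\rm TS}^2(n,m)\asymp R(n,m)$.
\end{theorem}

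Thus a second sample is as useful as exact knowledge of $g$ only when $m\gtrsim n^{2d/(d+1)}$. For $d=2$, the squared radius improves from $n^{-5/8}$ at $m=n$ to $n^{-2/3}$ at $m=n^{4/3}$. For $d\ge3$, the error in Theorem~\ref{thm:Q} exceeds $n^{-1/2}+\rho_{\rm TS}^2(n,\infty)$ by a power of $n$. The usual link between quadratic functionals and goodness of fit therefore fails for $\F$, even with the least favorable null.

\begin{theorem}\label{thm:LF}
Uniformly in finite $n$ and $m$,
\[
\rho_{\rm LF}^2(n,m)\asymp m^{-1}+R\big[\{n(n\wedge m)\}^{1/2},\,n\vee m\big].
\]
\end{theorem}

To compare with earlier work, fix a small separation $\varepsilon$. By Theorem~\ref{thm:TS}, goodness of fit needs $n_{\rm GoF}\asymp\varepsilon^{-(d+1)}$. By Theorem~\ref{thm:LF}, likelihood-free testing is possible, up to constants, exactly when
\[
m\gtrsim\varepsilon^{-2}\qquad\text{and}\qquad
n(n\wedge m)\gtrsim n_{\rm GoF}^2\,\max\big\{1,\ \varepsilon^{-2}(n\vee m)^{-1/d}\big\}.
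\]
Without the last factor, this is the region of \citet{gerber2024}. The factor is of constant order at both ends of the trade-off, where the larger sample reaches $\varepsilon^{-2d}$. It is a positive power of $1/\varepsilon$ on the boundary of the region at $m=n$.

Following \citet{cai2005}, we also ask whether a quadratic estimator would suffice. Call an estimator quadratic if it is a polynomial of degree at most two in finitely many integrals $\int\varphi_i\,dY$, with nonrandom $\varphi_i\in L_2(\Omega)$.

\begin{theorem}\label{thm:quadratic}
In the white noise model, the smallest maximal root mean squared error over $\F$ of a quadratic estimator of $Q(f)$ is of order $n^{-2/(d+2)}$.
\end{theorem}

So for $d\ge3$, no fixed basis or kernel can replace the first step. Finally, the rates carry over to independent sampling. After a reflection, the densities below are the block decreasing densities of \citet{biau2003}.

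\begin{corollary}\label{cor:density}
Fix $L\ge3$. Replace $\F$ by the coordinatewise nondecreasing probability densities on $\Omega$ that are bounded by $L$, and replace an observation with precision $n$ by $n$ independent draws. Then Theorems~\ref{thm:Q}--\ref{thm:LF} remain true, with constants depending on $d$ and $L$.
\end{corollary}

\section{Conclusion}
\label{sec:conclusion}

We determined the minimax rates for the quadratic functional and for goodness-of-fit, two-sample and likelihood-free testing over bounded isotonic functions of several variables. One quantity controls all of them: the number of cells needed after a pilot observation has located the steep regions as well as it can.

Our constants depend on $d$, and we have not considered growing dimension or separation in other $L_p$ norms. The results also do not cover regression with known noise variance, where squared responses carry additional information about $Q(f)$. Another natural question concerns piecewise smooth functions with smooth edges, for which the pilot would have to learn the orientation of an edge as well as its position.

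\newpage
\begin{center}{\large\bf Supplemental Materials}\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theHsection}{S\arabic{section}}

\section{Proof of Theorem~\ref{thm:steep}}

Write $x\in\Omega$ as $z+t\one$ with $t=\min_ix_i$. Then $z$ lies on one of the $d$ lower faces of $\Omega$, which have total area $d$, and $dx=dz\,dt$. Fix $z$, and let $\gamma(t)=g(z+t\one)$ for $t\in\mathbb R$. This function is nondecreasing with values in $[0,1]$. For an interval $I=[t_1,t_2)$, put $\mu(I)=\gamma(t_2)-\gamma(t_1)$. Call a dyadic interval of length $h_j$, $j\ge0$, {\em loaded} if $\mu(I)\ge a_j/9$. Let $\nu_j$ be the number of loaded intervals of that length. There are finitely many loaded intervals in all.

Suppose that $\gamma(t+4h_j)-\gamma(t-4h_j)\ge a_j$. Then one of the nine intervals of length $h_j$ centered on the interval containing $t$ is loaded. The set of such $t$ therefore has length at most $9h_j\nu_j$.

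Every loaded interval contains a minimal loaded interval, and the minimal ones are disjoint. Give weight $a_j$ to an interval of length $h_j$. A minimal interval $I$ of that length and all its ancestors have total weight at most $2a_j\le18\mu(I)$. Hence $\sum_ja_j\nu_j\le18$. Integration over $z$ gives \eqref{eq:pack}.

For the second statement, take $a_j=r/h_j$. If $A(x,r)>a_j$, there is an $i$ with $\delta(x,2h_i)>a_j$ and $h_i<r/a_j=h_j$. Thus $\delta(x,4h_j)\ge a_j$. If $A(x,r)\le a_0=r$, then $A(x,r)^2\le r$ because $A\le1$. Consequently,
\[
\int A(x,r)^2dx\le r+4\sum_{j\ge0}a_j^2\,\big|\{x:\delta(x,4h_j)\ge a_j\}\big|\le(1+648d)\,r ,
\]
where we used $a_j^2=ra_j/h_j$ and \eqref{eq:pack}. \qed

\section{Proof of Theorem~\ref{thm:partition}}

\paragraph{The pilot noise.}
For a cube $q$ of level $j\le J$, let $D(q)=E\widehat D(q)$. This is the average of $\delta(\cdot,3h_j)$ over $q$, so monotonicity gives
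\begin{equation}\label{eq:sandwich}
\delta(x,2h_j)\le D(q)\le\delta(x,4h_j)\qquad(x\in q).
\end{equation}
Put $m_0=2^{Jd}$ and $\xi(q)=\{\widehat D(q)-D(q)\}/\lambda_j$. Then
\[
\xi(q)=\sqrt{m_0}\Big(\int_\Omega\varphi_q\,dY_0-\int_\Omega\varphi_qg\Big),\qquad
\varphi_q=h_j^{-d/2}\big(1_{q+3h_j\one}-1_{q-3h_j\one}\big).
\]
We have $|\varphi_q|\le\sqrt{m_0}\,\lambda_j$ and $\sum_{j\le J}\lambda_j\le2$. For cubes $q,q'$ of levels $i\le j$, we have $|\int_\Omega\varphi_q\varphi_{q'}|\le2\cdot2^{-(j-i)d/2}\le2\cdot2^{-(j-i)}$. A sum of $\varphi_q$ over $l$ cubes of distinct levels is thus bounded by $2\sqrt{m_0}$ and has squared norm at most $6l$. For such cubes, Property~\ref{p:exp} and Markov's inequality give
\begin{equation}\label{eq:tails}
P\{\xi(q_i)\ge d+12\text{ for }i=1,\dots,l\}\le e^{-dl},\qquad
P\{\xi(q)\le-t\}\le e^{4-t}\quad(t\in\mathbb R).
\end{equation}

\paragraph{The number of cells.}
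Give a cube of level $j$ the weight $w_j=h_j^{d-1}\lambda_j$. Since $d\ge2$, the weights are nonincreasing in $j$, and $w_0\le1$. Call a cube of level $j$ {\em steep} if $D(q)\ge\lambda_j$. By \eqref{eq:sandwich} and \eqref{eq:pack} with $a_j=\lambda_j$, the steep cubes have total weight at most $162d$. A cube that is not steep is split in Step~1 only if $\xi(q)\ge d+12$.

Charge each cube reached in Step~1 to its nearest steep strict ancestor. A given steep cube has at most $2^{d(l+1)}$ descendants separated from it by exactly $l$ intermediate cubes, none of them steep. Each is reached with probability at most $e^{-dl}$ by \eqref{eq:tails}, and has no larger weight. Similarly, there are at most $2^{dl}$ cubes of level $l$ with no steep strict ancestor, and each is reached with probability at most $e^{-dl}$. As $\sum_l(2/e)^{dl}<\infty$, the expected total weight of the leaves is at most $C$.

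A leaf of level $j$ contains at most $1+(2h_j\lambda_j/r)^d$ cells of $\Pa_0$. Using $r\le h_J$ and $d\ge2$,
\[
1\le\frac{w_j}{w_J}=w_jh_J^{1-d}\le w_jh_Jr^{-d},\qquad
(h_j\lambda_j)^d=w_jh_J\,2^{(J-j)\{1-d(d-1)/2\}}\le w_jh_J .
\]
Hence $E\,\#\Pa_0\le Ch_Jr^{-d}$. Finally, $\#\mathcal S\le3^d\,\#\mathcal S_0$, and each split adds $2^d-1$ cells. So $k\le3^d\,\#\Pa_0$.

\paragraph{The size of $B$.}
Fix $x$. Let $q_j$ be the cube of level $j$ containing $x$, and put $y_j=D(q_j)/\lambda_j$. By \eqref{eq:sandwich}, $D(q_{j+1})\le\delta(x,2h_j)\le D(q_j)$. Thus $y_{j+1}\le y_j/2$, and also $y_J\le1$.

Let $X(x)$ be the value of $y_j$ at the leaf containing $x$. If $X(x)>t\ge1$, there is a $j<J$ with $y_j>t$ and $\xi(q_j)<d+13-y_j$. The numbers $y_j$ are deterministic, so \eqref{eq:tails} gives
\[
P\{X(x)>t\}\le\sum_{i\ge0}e^{d+17-2^it}\le Ce^{-t}.
\]
If the leaf has level $j$, then $s(x)\le\min(h_j,r/\lambda_j)$. Therefore $s(x)\,\delta\{x,2s(x)\}\le rX(x)$, and $\delta\{x,2s(x)\}\le A(x,2^lr)$ whenever $X(x)\le2^l$. It follows that
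\[
B\le\int A(x,r)^2dx+\sum_{l\ge1}\int1\{X(x)>2^{l-1}\}\,A(x,2^lr)^2dx .
\]
Minkowski's inequality and Theorem~\ref{thm:steep} yield
\[
(EB^2)^{1/2}\le Cr\Big\{1+\sum_{l\ge1}2^l\exp(-2^{l-2})\Big\}\le Cr .
\]

\paragraph{The deterministic bounds.}
The oscillation of $g$ on the cell of $\Pa_0$ containing $x$ is at most $\delta\{x,2s(x)\}$. Since $\Pa$ refines $\Pa_0$, we obtain $\|g-\Pi g\|^2\le B$.

Now let $u=f-g$, which is zero outside $\Omega$ under our extension. Let $q\in\Pa_0$ have side $s$, and put $q^\pm=q\pm s\one$. Each of these two cubes is inside $\Omega$ or disjoint from it. In the first case its parent equals or touches the parent of $q$, and so belongs to $\mathcal S$. The cube is then a union of cells of $\Pa$. In both cases, $u$ and $\Pi u$ have the same average over it, where $\Pi u$ is extended by zero.

Denote averages by bars. For $x\in q$, monotonicity gives
\[
u(x)\le\bar f(q^+)-\bar g(q^-)\le\bar u(q^+)+\delta(x,2s),\qquad
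u(x)\ge\bar f(q^-)-\bar g(q^+)\ge\bar u(q^-)-\delta(x,2s).
\]
Let $\mathcal M\psi(x)$ be the supremum of the averages of $|\psi|$ over axis-parallel cubes centered at $x$. Both $q^\pm$ lie in the cube of side $4s$ centered at $x$. Hence
\[
|u(x)|\le4^d\,\mathcal M(\Pi u)(x)+\delta\{x,2s(x)\}.
\]
The Hardy--Littlewood theorem states that $\mathcal M$ is bounded on $L_2(\mathbb R^d)$ \citep[Chapter~I]{stein1970}. This proves \eqref{eq:relative}. \qed

\section{Upper bounds in Theorems~\ref{thm:Q}--\ref{thm:LF}}
\label{sec:upper}

In Algorithm~\ref{alg:2}, $h_J\ge N^{-2/(d+1)}$ and $h_J\asymp\max\{p^{-1/d},N^{-2/(d+1)}\}$. Therefore
\[
1/n\le N^{-2/(d+1)}\le r\le h_J,\qquad r\asymp R(N,p).
\]
For known $g$, note that $R(n,3n^2)=R(n,\infty)$. Theorem~\ref{thm:partition} applies to the function observed by the pilot and gives
\begin{equation}\label{eq:budget}
Ek/N^2\le Cr^2,\qquad EB^2\le Cr^2 .
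\end{equation}
By Property~\ref{p:var}, formula \eqref{eq:T} holds conditionally on the pilot.

For estimation, $u=f$, and the conditional bias has absolute value $\|f-\Pi f\|^2\le B$. The mean squared error is thus at most $C(r^2+1/n)$.

For the tests, $u=f-g$. Fix $\eta>0$. Under the two-sample null, $ET^2\le Cr^2$, so the rejection probability is at most $\eta$ when $C_1$ is large. Next suppose that $\|u\|^2\ge C_2(r+1/n')$. By \eqref{eq:budget}, the pilot satisfies $B\le C_\eta r$ and $k/N^2\le C_\eta r^2$ with probability at least $1-\eta$. On this event, for large $C_2$, inequality \eqref{eq:relative} gives
\[
S:=\|\Pi u\|^2\ge cC_2(r+1/n').
\]
This is valid whether the pilot observes $g$ or $f$, since their roles can be exchanged. By Chebyshev's inequality, $T$ differs from its conditional mean by $S/2$ or more with probability at most
\[
\frac{96}{n'S}+\frac{432\,C_\eta r^2}{S^2}.
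\]
Choose $C_2$ so that this is at most $\eta$ and $S\ge2C_1r$. The conditional mean is $S$ in the two-sample problem. In the likelihood-free problem it is $S$ or $-S$, according as $Z$ observes $f$ or $g$. Every error probability is therefore at most $2\eta$, and we take $\eta=1/20$. Lastly, $1/n'\le r$ for two samples and $1/n'\le r+1/m$ in the likelihood-free problem. \qed

\section{Lower bounds in Theorems~\ref{thm:Q}--\ref{thm:LF}}
\label{sec:lower}

\paragraph{The prior.}
Let $H,M$ be positive integers, $h=1/H$ and $s=h/M$. Index the cubes of side $h$ by $\{0,\dots,H-1\}^d$, and group them by the sum of their indices. There are at most $dH$ groups, each with at most $H^{d-1}$ members. Choose a largest group and call its cubes {\em blocks}. Their number $K$ satisfies
\[
H^{d-1}/d\le K\le H^{d-1}.
\]
Divide each block into $M^d$ cells of side $s$, grouped into {\em layers} by their index sums in the same way. Layer $\ell$ has $k_\ell\le M^{d-1}$ cells. Let $\mathcal L$ be the set of layers with $k_\ell\ge M^{d-1}/(2d)$. The other layers contain at most $M^d/2$ cells, so $\#\mathcal L\ge M/2$.

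Define random functions $g$ and $v$ as follows. Outside the blocks, $v=0$. There $g=1/4$ on cubes with a smaller index sum than the blocks, and $g=3/4$ on cubes with a larger one. The blocks are treated independently. With probability $1/2$ a block is idle, and $g=1/2$ and $v=0$ on it. Otherwise draw $\ell$ uniformly from $\mathcal L$. Set $g=1/4$ below layer $\ell$, $g=1/2$ on it, and $g=3/4$ above it. Let $v=\pm1/4$ with independent fair signs on the cells of this layer, and $v=0$ on the rest of the block.

Points in distinct cubes with equal index sum are incomparable. Hence both $g$ and $g+v$ belong to $\F$. The number of blocks that are not idle is binomial, so
\begin{equation}\label{eq:energy}
E\|v\|^2\ge\frac{s}{64d^2},\qquad
P\Big(\|v\|^2\ge\frac{s}{128d^2}\Big)\ge1-\frac4K .
\end{equation}

\begin{lemma}\label{lem:chi}
Let $0\le\alpha\le\beta\le p$ and $ph^d\le1$. Given $(g,v)$, take three independent observations with precisions $\alpha$, $\beta-\alpha$ and $p-\beta$, omitting any with precision zero. Let $P_0$ be their marginal law when they observe $(g+v,g,g)$, and let $P_1$ be their marginal law when they observe $(g+v,g+v,g)$. Then
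\[
1+\chi^2(P_1,P_0)\le\exp\big\{(\beta^2-\alpha^2)\,s^{d+2}/h\big\}.
\]
\end{lemma}

\begin{proof}
Both laws are products over the blocks and their complement, and they agree on the complement. Consider one block. As a reference law, with expectation $E_*$, let all three functions equal $1/2$ there. Write $\langle\psi,\psi'\rangle=\omega^{-1}\int\psi\psi'$, with the integral over the block and $\omega\in\{1,1/2\}$ as in Property~\ref{p:lik}. Put $u=g-1/2$.

Let $\Lambda_\gamma(u,v)$ be the likelihood ratio given $(u,v)$, where $\gamma=\alpha$ for $P_0$ and $\gamma=\beta$ for $P_1$. By Property~\ref{p:lik}, for $\gamma,\gamma'\in\{\alpha,\beta\}$,
\[
E_*\Lambda_\gamma(u,v)\Lambda_{\gamma'}(u',v')
=\exp\big\{p\langle u,u'\rangle+\gamma\langle v,u'\rangle+\gamma'\langle u,v'\rangle+(\gamma\wedge\gamma')\langle v,v'\rangle\big\}.
\]
Here $p\langle u,u'\rangle\le ph^d/8\le1/8$.

Take two independent draws that are not idle, with layers $\ell$ and $\ell'$. Put $a=s^d/(16\omega)\le s^d/8$ and $F_\ell(\gamma)=\cosh(\gamma a)^{k_\ell}$. If $\ell=\ell'$, then $u$ and $u'$ vanish on the supports of $v$ and $v'$. Averaging the display over the signs gives $e^{p\langle u,u'\rangle}F_\ell(\gamma\wedge\gamma')$. If $\ell\ne\ell'$, then $\langle v,v'\rangle=0$, while $|u'|=1/4$ on layer $\ell$ and $|u|=1/4$ on layer $\ell'$. The average is then $e^{p\langle u,u'\rangle}F_\ell(\gamma)F_{\ell'}(\gamma')$.

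Let $L_0,L_1$ be the two mixture likelihood ratios on the block. Put $b_\ell=F_\ell(\beta)-F_\ell(\alpha)$ and $b=\max_\ell b_\ell$. The idle terms cancel in $L_1-L_0$. On expanding its square, the four terms combine to $e^{p\langle u,u'\rangle}b_\ell$ if $\ell=\ell'$, and to $e^{p\langle u,u'\rangle}b_\ell b_{\ell'}$ otherwise. Since $P(\ell=\ell')\le2/M$,
\[
E_*(L_1-L_0)^2\le\tfrac14e^{1/8}\,(2b/M+b^2).
\]
We have $\beta s^d\le M^{-d}$, so $F_\ell(\beta)\le\exp(k_\ell\beta^2a^2/2)\le2$. Thus $F_\ell'(\gamma)\le2k_\ell a^2\gamma$ on $[0,\beta]$, and
\[
b\le(\beta^2-\alpha^2)\,s^{2d}M^{d-1}/64\le1/M .
\]
The idle term gives $L_0\ge1/2$. The $\chi^2$ divergence on the block is therefore at most
\[
2E_*(L_1-L_0)^2\le2b/M\le(\beta^2-\alpha^2)\,s^{2d}M^{d-2}.
\]
Finally, $1+\chi^2$ is multiplicative over the $K\le h^{1-d}$ blocks, and $h^{1-d}s^{2d}M^{d-2}=s^{d+2}/h$.
\end{proof}

\paragraph{Choice of scales.}
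Given $\alpha<\beta\le p$, put $N_0^2=\beta^2-\alpha^2$ and
\[
H=\lceil p^{1/d}\rceil,\qquad r_*=(h/N_0^2)^{1/(d+2)},\qquad M=\lceil10h/r_*\rceil .
\]
Then $\frac12\min(h,r_*/10)\le s\le r_*/10$. Since total variation is at most $\frac12\sqrt{\chi^2}$, Lemma~\ref{lem:chi} gives
\begin{equation}\label{eq:choice}
\mathrm{TV}(P_0,P_1)\le0.02,\qquad
s\gtrsim\min\big\{p^{-1/d},\ (N_0^2p^{1/d})^{-1/(d+2)}\big\}.
\end{equation}
In every application below $K\to\infty$ with $n$. We may thus assume that the event in \eqref{eq:energy} has probability at least $0.99$.

\paragraph{Theorem~\ref{thm:TS}.}
Suppose first that $m\le n^{2d/(d+1)}$, and take $(\alpha,\beta,p)=(0,n,n+m)$. Then $P_0$ is a mixture of null laws. Under $P_1$ we have $f=g+v$, and by \eqref{eq:energy} and \eqref{eq:choice}, $\|f-g\|^2\ge cR(n,m)$ with probability at least $0.99$. At this separation, the errors of any test sum to at least $0.97$.

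If $m>n^{2d/(d+1)}$, take $M=1$ and $H=\lceil10n^{2/(d+1)}\rceil$. Now $g=1/2$ on every block, so $g$ is nonrandom and may be revealed. We have $nh^d\le1$ and $n^2h^{d+1}\le10^{-3}$. Lemma~\ref{lem:chi} with $(\alpha,\beta,p)=(0,n,n)$ again bounds the total variation by $0.02$, and $s=h\asymp R(n,m)$.

\paragraph{Theorem~\ref{thm:Q}.}
Let $f_t$ equal $1/2-t$ for $x_1<1/2$ and $1/2+t$ otherwise, so that $Q(f_t)=1/4+t^2$. By Property~\ref{p:lik}, the laws at $t=1/8$ and $t=1/8+0.01n^{-1/2}$ are within $0.02$ in total variation. This gives the term $n^{-1/2}$, which dominates when $d=2$.

For $d\ge3$, take $(\alpha,\beta,p)=(0,n,n)$, so that $s\gtrsim R(n,n)\ge n^{-1/2}$. Let $\theta_0$ and $\theta_1$ be the prior means of $Q(g)$ and $Q(g+v)$. The signs are symmetric, so $\Delta:=\theta_1-\theta_0=E\|v\|^2\gtrsim s$. Under either prior, $Q$ is a constant plus $K$ independent terms in $[0,h^d]$. Its standard deviation is at most
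\[
\zeta=h^{(d+1)/2}\le(h/n)^{1/2}=o(s).
\]
Suppose that $\widehat Q$ has maximal root mean squared error $\epsilon$. Comparing $\widehat Q$ with $(\theta_0+\theta_1)/2$ tests $P_0$ against $P_1$ with total error at most $8(\epsilon+\zeta)^2/\Delta^2$. This must be at least $0.98$, so $\epsilon\gtrsim s$.

\paragraph{Theorem~\ref{thm:LF}.}
The term $1/m$ follows from the pair $f_t$ with $t=1/8$ and $t=1/8+0.01m^{-1/2}$, even when both functions are known.

Let $m\ge n$, and use the prior constructed for Theorem~\ref{thm:TS} with precisions $(n,n+m)$. By Property~\ref{p:split}, the law of $(Y^f,Y^g,Z)$ when it observes $(g+v,g,g)$ is within $0.02$ of its law when it observes $(g,g,g)$. The same holds for $(g,g+v,g)$. These two configurations have opposite correct answers and laws within $0.04$ of each other. In both, $\|v\|^2\ge cR(n,m)$ with probability at least $0.99$. This proves the bound.

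Let $m<n$ and $N^2=nm$. If $n\le N^{2d/(d+1)}$, take $(\alpha,\beta,p)=(n,n+m,2n+m)$. Identify the three observations in Lemma~\ref{lem:chi} with $Y^f$, $Z$ and $Y^g$, in that order, where $f=g+v$. Then $Z$ observes $g$ under $P_0$ and $f$ under $P_1$. Since $N_0\asymp N$ and $p\asymp n$, \eqref{eq:choice} gives $s\gtrsim R(N,n)$. If instead $n>N^{2d/(d+1)}$, then $n>m^d$ and $R(N,n)=(nm)^{-1/(d+1)}\le1/m$, a case already covered. \qed

\section{Proof of Theorem~\ref{thm:quadratic}}

For the upper bound, use a regular dyadic grid of side $r\asymp n^{-2/(d+2)}$, with $k=r^{-d}$ cells, and the estimator $\sum_qY(q)^2/|q|-k/n$. Its bias is at most $\int\delta(x,2r)^2dx\le\int A(x,r)^2dx\le Cr$, with $\delta$ and $A$ computed for $f$. Its variance is at most $4/n+2k/n^2\lesssim r^2$.

For the lower bound, use the prior of Section~\ref{sec:lower} with $H=1$ and $M=\lceil n^{2/(d+2)}\rceil$, so that $s=1/M$. By enlarging their span, we may assume that the $\varphi_i$ are orthonormal and include the normalized indicators of all cells $q$. Let $\Gamma$ be the symmetric matrix of the quadratic part of the estimator, and let $\epsilon$ be its maximal root mean squared error. The variance is at least $2\|\Gamma\|_F^2/n^2$, so the Frobenius norm satisfies $\|\Gamma\|_F\le n\epsilon$.

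A cell $q$ lies in the support of $v$ with probability $\pi_q\le1/M=s$. Averaging over the independent signs, the means of the estimator under $g+v$ and under $g$ differ in absolute value by
\[
\frac{s^d}{16}\Big|\sum_q\pi_q\Gamma_{qq}\Big|\le s^{1+d/2}\|\Gamma\|_F\le\epsilon .
\]
The means of the target differ by $E\|v\|^2$, and each bias is at most $\epsilon$. By \eqref{eq:energy}, $3\epsilon\ge s/(64d^2)$. \qed

\section{Proof of Corollary~\ref{cor:density}}

For the upper bounds, retain a Poisson number of the $n$ draws, with mean $n/2$. Except with probability $e^{-cn}$, this produces a Poisson observation of $f/L\in\F$ with precision $nL/2$. Treat the other samples likewise and apply Section~\ref{sec:upper}, where the errors sum to at most $1/5$. For estimation, multiply by $L^2$ and truncate to $[0,L]$, so that the exceptional event is negligible.

For the lower bounds, all functions in Section~\ref{sec:lower} take values in $[1/4,3/4]$. After normalization they are monotone densities bounded by $3$. A Poisson observation with precision $8n$ supplies $n$ independent draws from the normalized function, except with probability $e^{-cn}$. Each lower bound came from a test between two priors, so it remains to check that normalization preserves the separations. This is clear for the functions $f_t$, which all have integral $1/2$.

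For the tests, $v$ is supported on a set of measure at most $s\le1/2$. Put $\kappa=\int(g+v)/\int g$. The distance between the normalized versions of $g+v$ and $g$ is at least $\|v-(\kappa-1)g\|$. This norm is at least $\|v\|-|\kappa-1|$. It is also at least $|\kappa-1|/6$, as is seen by restricting to the set where $v=0$. Hence it is at least $\|v\|/7$.

For estimation with $d\ge3$, the target becomes $Q(f)/(\int f)^2$. Under both priors, $\int f$ has the same mean $\mu\in[1/4,3/4]$ and standard deviation at most $\zeta=o(s)$. Under prior $i$ the target is therefore $\theta_i/\mu^2+o_P(s)$. These two values differ by at least $\Delta\gtrsim s$. \qed

\end{document}
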